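\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks, citecolor=red, linkcolor=red]{hyperref}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\Aa{\mathcal{A}}
\def\Bb{\mathcal{B}}
\def\Mm{\mathcal{M}}
\def\ia{\mathfrak{a}}
\def\ib{\mathfrak{b}}
\def\idj{\mathfrak{j}}
\def\ik{\mathfrak{k}}
\def\ir{\mathfrak{r}}
\def\is{\mathfrak{s}}
\def\iy{\mathfrak{y}}
\def\Fld{\mathrm{Fld}}

\theoremstyle{plain}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lma}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic growth of dimension series]{The quadratic growth of dimension series in groups and in exact Mal'tsev categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}We compare nilpotency class with polynomial degree. For every group, the integral dimension subgroup $D_{24c^2+1}$ is contained in the term $\gamma_{c+1}$ of the lower central series, and no function of $c$ with less than quadratic growth has this property. This solves Plotkin's problem with the optimal order of growth.

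The same bound holds in every pointed exact Mal'tsev category with binary sums and enough projectives: the elements of an $n$-folded object are separated by abelian-group-valued functors of degree at most $24n^2$.\end{abstract}

\subjclass{20C07, 20F14, 20F18, 18E13}
\keywords{Nilpotency, dimension subgroup, Plotkin's problem, polynomial functor, Mal'tsev category}

\maketitle

\tableofcontents

\section*{Introduction}

This article is concerned with the relationship between \emph{nilpotency} and \emph{polynomial degree}. We determine, up to a constant factor, the degree of the polynomial maps needed to separate the elements of a nilpotent group of given class. We then carry the answer over to the functor calculus which Berger and Bourn \cite{BB} have developed for exact Mal'tsev categories.

Berger and Bourn construct a universal endofunctor $J^n$ of degree $\leq n$, whose values they call \emph{$n$-folded} objects. For a group $G$ one has $J^n(G)=G/\gamma_{n+1}(G)$. The older calculus of Eilenberg-Mac Lane \cite{EM} deals with functors taking values in \emph{abelian groups}. Applied to the augmentation ideal $\varpi$ of the group ring $\ZZ G$, it produces the quotients $\varpi/\varpi^{n+1}$, and thereby the \emph{dimension subgroups}
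$$D_n(G)=G\cap(1+\varpi^n)\supset\gamma_n(G).$$
To compare the two calculi is therefore to compare these two series of subgroups.

The series agree for free groups by the work of Magnus and Witt, cf. \cite{MKS}. Rips \cite{Ri} found a group with $D_4\not=\gamma_4$. Sjogren \cite{Sj} bounded the exponent of $D_n/\gamma_n$ in terms of $n$, and Bartholdi-Mikhailov \cite{BM} showed that every abelian group of bounded exponent embeds into such a quotient. These results do not say how far the dimension series may lag behind the lower central series. \emph{Plotkin's problem} \cite{Pl} asks whether for each $c$ there is an integer $d$ such that
$$D_{d+1}(G)\subset\gamma_{c+1}(G)\quad\text{for all groups }G,$$
cf. Hartley \cite{Ha} and Mikhailov-Passi \cite[Chapter 2]{MP}. We denote the least such integer by $d(c)$. For a finitely generated metabelian group the two series eventually agree, by Gupta-Hales-Passi \cite{GHP}. In the other direction, Ionin-Mikhailov-Petrov \cite{IMP} have recently constructed Lie rings whose dimension series is constant and non-zero from the index $N+4$ to the index $2N+4$, and vanishes afterwards. We know of no published proof that $d(c)$ exists for all $c$.

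Our main result is that $d(c)$ exists and grows \emph{quadratically}:
$$\tfrac29\,c^2\leq d(c)\leq 24\,c^2$$
(cf. Theorems \ref{upper} and \ref{lower}). In particular, the dimension series and the lower central series of any group have the same intersection, and every nilpotent group embeds into the adjoint group of a nilpotent ring (cf. Corollary \ref{omega}).

The function $d$ is not specific to groups. In any pointed exact Mal'tsev category with binary sums and enough projectives, the elements of an $n$-folded object are separated by abelian-group-valued functors of degree $\leq d(n)$ (cf. Theorem \ref{maltsev}). The two calculi thus detect the same elements, and the worst possible loss of degree is quadratic. For loops, this compares the dimension series studied by Mostovoy \cite{Mos} with the Higgins commutators (cf. Corollary \ref{loops}).

For the upper bound one may assume that $G$ is a finite $p$-group of class $\leq c$. The logarithm has degree $c$ and would separate the elements of $G$, were it not for a denominator $q\leq 2c$ (cf. Proposition \ref{denominator}). This part of the argument is in the tradition of Lazard \cite{La2} and Sjogren \cite{Sj}. The new ingredient removes the denominator at the cost of multiplying the degree by $6q$. In the trivial identity $g^{-1}g=1$, we replace each product of two $p$-adic coordinates by a \emph{truncated product}, which retains only a triangular part of the long multiplication. The resulting map is insensitive to small variations of the factor $g^{-1}$, but records those of the factor $g$ (cf. Proposition \ref{Psi}).

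The lower bound rests on Jacobson's formula for the $p$-th power of a sum, as do the counterexamples of Cartier \cite{Ca} and Cohn \cite{Co} to the Birkhoff-Witt theorem. From Rips \cite{Ri} and Bartholdi-Mikhailov \cite{BM} we take the idea of assigning large weights to high powers of elements, at widely separated scales. We arrange these weights by means of a signed martingale, in such a way that a product in the group ring can collect $p$ of them whereas a non-trivial commutator collects at most one.\vspace{1ex}

Two questions are left open. Our examples give $d(c)\geq(\frac14-o(1))c^2$, and we do not know whether $\frac14$ is the correct constant. Nor do we treat the dimension subrings of Lie rings, for which truncated products have no evident substitute.\vspace{1ex}

The article has five sections.\vspace{1ex}

Section \ref{S1} recalls polynomial maps and shows that $d(c)$ may be computed with arbitrary filtered groups.

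Section \ref{S2} bounds the denominators of the logarithm and introduces truncated products.

Section \ref{S3} turns the map obtained from truncated products into a polynomial map on the given group, and proves the upper bound.

Section \ref{S4} constructs the groups which give the lower bound.

Section \ref{S5} extends the result to exact Mal'tsev categories.

\section{Polynomial maps and filtered groups}\label{S1}

\subsection{Polynomial maps}--\vspace{1ex}

A map $f:G\to A$ from a group to an abelian group will always be extended linearly to $\ZZ G$. It is \emph{of degree $\leq d$} if $f(\varpi^{d+1})=0$, cf. Passi \cite{Pa}. We put $\varpi^i=\ZZ G$ for $i\leq0$, so that a map of negative degree is zero. A map of degree $\leq d$ is constant on $D_{d+1}(G)$. We write
$$\Delta_rf(g)=f(gr)-f(g),$$
and call $f$ \emph{invariant} under a subgroup $R$ if $\Delta_rf=0$ for all $r\in R$.

The degree is unchanged by precomposition with inversion or with a surjective homomorphism. The degree of a pointwise product is at most the sum of the degrees, because the diagonal of $\ZZ G$ takes $\varpi^n$ into $\sum_{i=0}^n\varpi^i\otimes\varpi^{n-i}$. Hence, substituting maps $G\to\QQ_p$ of degree $\leq c$ into a rational polynomial of degree $\leq e$ gives a map of degree $\leq ce$.

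We need two classical results, cf. \cite{MKS,La1,Pa}.

The first is the \emph{Magnus-Witt theorem}. If $F$ is free on finitely many generators $x_i$, then $\ZZ F/\varpi^{n+1}$ is the free ring on the $x_i-1$, modulo the words of length $>n$. Moreover, $\gamma_n(F)/\gamma_{n+1}(F)$ embeds into $\varpi^n/\varpi^{n+1}$.

The second is the \emph{Jennings-Lazard formula}. For any group $G$ and any prime $p$,
$$Z_w(G):=G\cap(1+p\ZZ G+\varpi^w)=\prod_{ip^j\geq w}\gamma_i(G)^{p^j}.$$
In particular, a surjection $F\to G$ takes $Z_w(F)$ onto $Z_w(G)$.

\begin{lma}\label{digits}Let $t:G\to\ZZ_p$ be of degree $\leq c$, and let $j\geq1$. If $g\in Z_w(G)$ with $w>cp^{j-1}$, then $t(g)\equiv t(1)$ modulo $p^j$.\end{lma}

\proof For $i<j$ the map $\binom{t-t(1)}{p^i}$ takes values in $\ZZ_p$, has degree $<w$ and vanishes at $1$. Its value at $g$ is therefore divisible by $p$. By Lucas' congruence this value is, modulo $p$, the $i$-th $p$-adic digit of $t(g)-t(1)$.\endproof

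\subsection{Filtered groups}--\vspace{1ex}

A \emph{filtered group} is a group with a chain of subgroups $G=G_1\supset G_2\supset\cdots$ such that $[G_i,G_j]\subset G_{i+j}$. It has \emph{length $\leq c$} if $G_{c+1}=1$. We denote by $\varpi_n$ the span of the products $(g_1-1)\cdots(g_k-1)$ with $g_j\in G_{i_j}$ and $i_1+\cdots+i_k\geq n$. This is an ideal containing $\varpi^n$.

The next proof uses the polynomial sequences of Lazard \cite{La1}, described through Host-Kra cubes as in Green-Tao \cite[Section 6]{GT}.

\begin{lma}\label{embed}Every filtered group $G$ of length $\leq c$ embeds into a nilpotent group $\tilde G$ of class $\leq c$ in such a way that $G_i\subset\gamma_i(\tilde G)$ for all $i$.\end{lma}

\proof For $S\subset\{1,\dots,k\}$ and $g\in G$, let $g^{[S]}:\{0,1\}^k\to G$ take the value $g$ at those $\epsilon$ with $\epsilon_i=1$ for all $i\in S$, and the value $1$ elsewhere. Let $C^k_w$ be the group generated by the $g^{[S]}$ with $g\in G_{w+|S|}$. The identity $[g^{[S]},h^{[T]}]=[g,h]^{[S\cup T]}$ shows that $C^k_1\supset C^k_2\supset\cdots$ is a filtered group. Restriction to the faces $\epsilon_{k+1}=0$ and $\epsilon_{k+1}=1$ gives two homomorphisms $C^{k+1}_w\to C^k_w$. They agree modulo $C^k_{w+1}$, as one sees on generators.

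Let $P_w$ be the group of those $f:\ZZ\to G$ for which $\epsilon\mapsto f(n+\epsilon_1+\cdots+\epsilon_k)$ belongs to $C^k_w$ for all $n$ and $k$. The $P_w$ form a filtered group of length $\leq c$. They are stable under the shift, which acts trivially on $P_w/P_{w+1}$. Hence $\tilde G=P_1\rtimes\ZZ$ has the central series $\tilde G\supset P_2\supset\cdots\supset P_{c+1}=1$. We embed $G$ as the constant sequences.

For $g\in G_i$, Vandermonde's identity shows that $n\mapsto g^{\binom n{i-1}}$ belongs to $P_1$. Taking $i-1$ successive commutators with the shift gives the constant sequence $g$.\endproof

\begin{prp}\label{reduction}For positive integers $c$ and $d$ the following conditions are equivalent:
\begin{itemize}
\item[(a)]$D_{d+1}(G)\subset\gamma_{c+1}(G)$ for every group $G$;
\item[(b)]$D_{d+1}(G)=1$ for every group $G$ of prime power order and class $\leq c$;
\item[(c)]$G\cap(1+\varpi_{d+1})=1$ for every filtered group $G$ of length $\leq c$.
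\end{itemize}\end{prp}

\proof Condition (a) implies (c) by Lemma \ref{embed}, because $\varpi_{d+1}$ maps into $\varpi(\tilde G)^{d+1}$. Clearly (c) implies (b). In proving that (b) implies (a) we may suppose that $G$ has class $\leq c$. An element of $D_{d+1}(G)$ lies in $D_{d+1}(H)$ for some finitely generated subgroup $H$. Since $H$ is nilpotent, its elements are separated by its quotients of prime power order.\endproof

\section{Logarithms and truncated products}\label{S2}

In this section and the next, $G=F/R$ is a finite $p$-group of class $\leq c$, where $F$ is free of finite rank. We denote by $q=p^\lambda$, $\lambda\geq0$, the least power of $p$ such that $q(p-1)>c$. Thus $q\leq pc/(p-1)\leq2c$.

The ring $\Aa=\ZZ_pF/\varpi^{c+1}$ is a free $\ZZ_p$-module of finite rank. An element of $F$ and its image in $\Aa$ are denoted by the same letter. Let $\ia$ be the augmentation ideal of $\Aa$, and let $\ir$ be the ideal spanned by the $g(r-1)$ with $g\in F$ and $r\in R$.

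\subsection{The denominators of the logarithm}--\vspace{1ex}

Logarithm and exponential are inverse bijections between $1+\QQ\ia$ and $\QQ\ia$. We put $x*y=\log(e^xe^y)$. The component of degree $k$ of this Hausdorff series is $p^{-\lfloor(k-1)/(p-1)\rfloor}$ times a $\ZZ_p$-linear combination of Lie monomials, cf. \cite[Chapter II, \S8]{Bou} and \cite{La2}.

\begin{prp}\label{denominator}If $z\in F$ and $z-1\in q\ir$, then $z\in R$.\end{prp}

\proof Let $\Gamma$ and $\bar R$ be the closures of the images of $F$ and $R$ in $1+\ia$. The Magnus-Witt embeddings remain injective after tensoring with $\ZZ_p$. Hence $\Gamma$ is the pro-$p$ completion of $F/\gamma_{c+1}(F)$, and $\Gamma/\bar R=G$. Consider the closed normal subgroups
$$H=\Gamma\cap(1+p\ia+\ia^q)\quad\text{and}\quad K=\bar R\cap H.$$
Let $\mathfrak h$ and $\Lambda$ be the $\ZZ_p$-spans of $\log H$ and $\log K$.

The action of $F$ on $\QQ\ia$ by conjugation is annihilated by $\varpi^c$. It therefore extends to an action of $\QQ\Aa$, written $u\cdot y$, and $\Lambda$ is an $\Aa$-submodule. Since $\mathrm{ad}(\log h)=\log\mathrm{Ad}(h)$, we have $[x,y]=x\cdot y$ for $x\in\mathfrak h$. We claim that
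\begin{equation}\label{bch}
x*y-x-y\in\ia\cdot y\quad\text{and}\quad(x+y)*(-x)-y\in\ia\cdot y\qquad(x\in\mathfrak h,\ y\in\Lambda).
\end{equation}
For an element $u=\sum c_WW$ of $\QQ\Aa$, written in the basis of words, put $v(u)=\min(v_p(c_W)+|W|/c)$. Then $v(uu')\geq v(u)+v(u')$. An element of $\QQ\ia$ with $v>0$ lies in $\ia$, because $|W|\leq c$. For $h\in H$ we have $v(h-1)\geq\min(1+\frac1c,\frac qc)>\frac1{p-1}$. As $v_p(k)\leq\frac{k-1}{p-1}$, it follows that $v>\frac1{p-1}$ on $\mathfrak h$. Consequently
$$p^{-\lfloor(k-1)/(p-1)\rfloor}x_1\cdots x_{k-1}\in\ia\qquad(k\geq2,\ x_i\in\mathfrak h).$$
A Lie monomial of length $k\geq2$ in $x,y$ is an integral combination of the elements $(x_1\cdots x_{k-1})\cdot y$ with $x_i\in\{x,y\}$. This proves (\ref{bch}).

We show next that $\Lambda=\log K$. Put $\Lambda_k=\ia^k\cdot\Lambda$, so that $\Lambda_c=0$. By (\ref{bch}), the operation $*$ induces addition on $\Lambda_k/\Lambda_{k+1}$. Since $K$ is closed, the image of $\Lambda_k\cap\log K$ in this quotient is a $\ZZ_p$-submodule. We check by induction that it is the whole quotient, which is clear for $k=0$. If this holds for $k$, then $\Lambda_{k+1}/\Lambda_{k+2}$ is spanned by the $y'=(g-1)\cdot y$ with $g\in F$ and $y\in\Lambda_k\cap\log K$. The element $(y+y')*(-y)$ belongs to $\log K$ by normality of $K$, and is congruent to $y'$ modulo $\Lambda_{k+2}$ by (\ref{bch}). This completes the induction. Thus $\Lambda_k=(\Lambda_k\cap\log K)*\Lambda_{k+1}$, and $\Lambda_k\subset\log K$ follows by descending induction.

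The coefficient of a word $W$ in $g$ is a map of degree $\leq|W|$ on $F$. By the product rule, so is its coefficient in $\log g$. Hence there is a $\ZZ_p$-linear map $\ell:\Aa\to\QQ\ia$ with $\ell(g)=\log g$ for $g\in F$. All $q$-th powers lie in $H$. For $g\in F$ and $r\in R$ we therefore have $(gr)^q\in g^qK$, and (\ref{bch}) gives
$$q\,\ell(g(r-1))=\log((gr)^q)-\log(g^q)\in\Lambda.$$
Thus $\ell(q\ir)\subset\Lambda$. It follows that $\log z=\ell(z-1)\in\log K$, so that $z$ is trivial in $G$.\endproof

\subsection{Truncated products}--\vspace{1ex}

For functions of an integer variable, let $U$ denote the shift and put $\Delta=U-1$. Since $\Delta^{p^i}\equiv U^{p^i}-1$ modulo $p$, induction on $k$ gives
\begin{equation}\label{periodic}
\Delta^{kp^i}u\equiv0\pmod{p^k}\quad\text{for every }u:\ZZ\to\ZZ\text{ of period }p^i.
\end{equation}

\begin{lma}\label{phi}There is an integer-valued polynomial $\phi\in\QQ[x,y]$ of degree $\leq6q$ such that, for all $m\geq0$, all $x,y\in\ZZ_p$ and all $s,t\in p^m\ZZ_p$,
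\begin{equation}\label{half}
\phi(x+s,y+t)-\phi(x,y)\equiv xt\pmod{p^{m+\min(m,\lambda)}}.
\end{equation}\end{lma}

\proof Write $x=\sum x_ip^i$ and $y=\sum y_jp^j$ with digits in $\{0,\dots,p-1\}$, and put
$$\phi_0(x,y)=\sum_{i<\lambda}\;\sum_{j\geq i}x_iy_jp^{i+j}=\sum_{i<\lambda}p^{2i}x_i\lfloor y/p^i\rfloor.$$
Adding $s$ to $x$ affects only the digits $x_i$ with $i\geq m$. It changes $\phi_0$ by a multiple of $p^{2m}$, and not at all if $m\geq\lambda$. The complementary sum $xy-\phi_0$ runs over the pairs with $i\geq\lambda$ or $i>j$, so that adding $t$ to $y$ changes it by a multiple of $p^{m+\min(m,\lambda)}$. Hence $\phi_0$ satisfies (\ref{half}).

The function $x_i$ has period $p^{i+1}$, and $\Delta\lfloor y/p^i\rfloor$ has period $p^i$. Put $k=2(\lambda-i)+2$. By (\ref{periodic}), the functions $x_i$ and $\lfloor y/p^i\rfloor$ agree modulo $p^k$ with their Newton series truncated in degrees $kp^{i+1}$ and $kp^i$ respectively. For $i<\lambda$ these degrees are at most $4q$ and $2q$. Substituting the truncated series gives an integer-valued polynomial $\phi$, of degree $\leq4q$ in $x$ and $\leq2q$ in $y$, which agrees with $\phi_0$ modulo $p^{2\lambda+2}$. Thus (\ref{half}) holds for $m\leq\lambda+2$.

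For $m\geq\lambda+2$, continuity shows that (\ref{half}) amounts to the divisibility by $p^{m+\lambda}$ of all values of $(U_x^{p^m}-1)\phi$ and $(U_y^{p^m}-1)(\phi-xy)$. One passes from $m$ to $m+1$ by applying, in the relevant variable, the operator
$$1+U^{p^m}+\cdots+U^{(p-1)p^m}\in\Delta^{(p-1)p^m}+p\ZZ[U].$$
The two polynomials have degree $<4q\leq(p-1)p^m$ in that variable, so that this power of $\Delta$ annihilates them. A factor $p$ is therefore gained at each step.\endproof

\begin{prp}\label{Psi}There is a map $\Psi:F\to\Aa$ of degree $\leq6cq$ with the following property. If $0\leq j\leq\lambda$, and $g,h\in F$ satisfy $h-g\in\ir\cap p^j\Aa$, then
$$\Psi(h)-\Psi(g)\equiv g^{-1}h-1\pmod{p^j\ir}.$$\end{prp}

\proof Choose a basis $(e_i)$ of $\Aa$ such that $\ir=\bigoplus p^{a_i}\ZZ_pe_i$, where $0\leq a_i\leq\infty$ and $p^\infty=0$. Let $(\xi_i)$ be the dual basis and put
$$\Psi(g)=\sum_{i,k}\phi\big(\xi_i(g^{-1}),\xi_k(g)\big)\,e_ie_k.$$
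The arguments of $\phi$ have degree $\leq c$, so that $\Psi$ has degree $\leq6cq$.

Both $h-g$ and $h^{-1}-g^{-1}$ belong to the ideal $\ir\cap p^j\Aa$. Fix $i,k$, and put $a=\min(a_i,a_k)$ and $m=\max(a,j)$. In passing from $g$ to $h$, both arguments of $\phi$ vary by multiples of $p^m$. By Lemma \ref{phi} the corresponding summand varies by $\xi_i(g^{-1})\xi_k(h-g)e_ie_k$, up to a multiple of $p^{a+j}e_ie_k$. This is trivially true if $a=\infty$. Since $\ir$ is a two-sided ideal, $p^ae_ie_k\in\ir$. Summation over $i,k$ gives $g^{-1}(h-g)$ modulo $p^j\ir$.\endproof

\section{Invariance and the quadratic upper bound}\label{S3}

Proposition \ref{Psi} is most precise for those elements of $R$ which are $p$-adically close to $1$. The other elements will be dealt with by choosing coset representatives, one layer at a time. We abbreviate $Z_w=Z_w(F)$ and $R_w=R\cap Z_w$.

\subsection{The level of a polynomial map}--\vspace{1ex}

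Fix an integer $m\geq1$ and put $\kappa=pm$. The ideals $\idj_n=\sum_{k\geq0}p^k\varpi^{n-\kappa k}$ of $\ZZ F$ satisfy $\idj_i\idj_n\subset\idj_{i+n}$. A map $h:F\to A$ has \emph{level $\leq n$} if $h(\idj_{n+1})=0$, i.e. if $p^kh$ has degree $\leq n-\kappa k$ for all $k\geq0$. Such a map has degree $\leq n$ and is annihilated by a power of $p$. We write $[x]\in\{0,\dots,p-1\}$ for the residue of an integer $x$.

\begin{lma}\label{level}Let $h:F\to A$ have level $\leq n$.
\begin{itemize}
\item[(a)]For $u\in\idj_i$, the map $g\mapsto h(gu)$ has level $\leq n-i$;
\item[(b)]If $t:F\to\ZZ$ has degree $\leq w$, where $1\leq w\leq m$, and if $0\leq\alpha<p$, then $\binom{[t]}{\alpha}h$ has level $\leq n+\alpha w$.
\end{itemize}\end{lma}

\proof Part (a) is immediate. For (b), note that multiplication by an integer-valued map of degree $\leq e$ raises the level by at most $e$, while multiplication by $p$ lowers it by $\kappa$. Applying (\ref{periodic}) to $\Delta\lfloor x/p\rfloor$, we see that $[x]=x-p\lfloor x/p\rfloor$ has a Newton series
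$$[x]=x+\sum_{j\geq2}c_j\binom xj\quad\text{with}\quad c_j\in p^{\lceil j/p\rceil}\ZZ.$$
This series is finite modulo each power of $p$. Since $jw\leq\kappa\lceil j/p\rceil$, multiplication by $[t]$ raises the level by at most $w$. As $\alpha!$ is prime to $p$, part (b) follows.\endproof

\begin{prp}\label{straighten}Let $1\leq u\leq m$. Let $f:F\to A$ be of degree $\leq D$ and invariant under $R_{m+1}$, and assume that $p^M\Delta_rf=0$ for all $r\in R_u$.

Then there is a map $f':F\to A$ of degree $\leq D+Mpm$ which is invariant under $R_u$, agrees with $f$ on $Z_{m+1}$, and satisfies $p^M(f'-f)=0$.\end{prp}

\proof Put $n=D+M\kappa$ and $f_{m+1}=f$. For $w=m,m-1,\dots,u$ we construct an $R_w$-invariant map $f_w$ such that $f_w-f$ has level $\leq n$.

The assignment $r\mapsto r-1$ embeds $R_w/R_{w+1}$ into the augmentation ideal of $\FF_pF/\varpi^{w+1}$. Choose $r_1,\dots,r_k\in R_w$ representing a basis of $R_w/R_{w+1}$. Choose linear forms on $\FF_pF/\varpi^{w+1}$ such that the $l$-th one takes the value $-1$ at $r_l-1$, and vanishes at $1$ and at the other $r_i-1$. Since $\ZZ F/\varpi^{w+1}$ is free abelian, they lift to maps $t_l:F\to\ZZ$ of degree $\leq w$. Define
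$$\rho_w(g)=r_1^{[t_1(g)]}\cdots r_k^{[t_k(g)]}\quad\text{and}\quad f_w(g)=f_{w+1}(g\rho_w(g)).$$
For $r\in R_w$ we have $t_l(gr)\equiv t_l(g)+t_l(r)$ modulo $p$, and $r\equiv\prod r_l^{-t_l(r)}$ modulo $R_{w+1}$. Hence $r\rho_w(gr)\in\rho_w(g)R_{w+1}$, and $f_w$ is $R_w$-invariant.

For $r\in R_w$, the map $\Delta_rf$ has degree $\leq D$ and is annihilated by $p^M$. Its level is thus $\leq D+(M-1)\kappa\leq n-w$. Moreover $r-1\in\varpi^w+p\ZZ F\subset\idj_w$. By Lemma \ref{level}a applied to $f_{w+1}-f$, the map $\Delta_rf_{w+1}$ has level $\leq n-w$ as well. Now
$$f_w(g)-f_{w+1}(g)=\sum_{\alpha\not=0}\;\prod_l\binom{[t_l(g)]}{\alpha_l}\,f_{w+1}\big(g(r_1-1)^{\alpha_1}\cdots(r_k-1)^{\alpha_k}\big),$$
where $0\leq\alpha_l<p$. Isolating the rightmost factor $r_l-1$, we see from Lemma \ref{level}a that the last map in each summand has level $\leq n-w\sum\alpha_l$. Each summand has therefore level $\leq n$ by Lemma \ref{level}b, which completes the induction.

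Put $f'=f_u$. Then $f'(g)=f(g\rho(g))$ for some $\rho(g)\in R_u$, whence $p^M(f'-f)=0$. For $g\in Z_{m+1}$ all $\rho_w(g)$ are trivial, whence $f'(g)=f(g)$.\endproof

\subsection{Plotkin's problem}

\begin{thm}\label{upper}For every group $G$ and every $c\geq1$ one has $D_{24c^2+1}(G)\subset\gamma_{c+1}(G)$.\end{thm}

\proof By Proposition \ref{reduction} and the inequality $q\leq2c$, it suffices to show that $D_{12cq+1}(G)=1$ for the finite $p$-group $G=F/R$ of Section \ref{S2}.

On the subgroup of those $r\in R$ for which $r-1\in q\Aa$, the assignment $r\mapsto r-1$ is a homomorphism into $\ir/q\ir$. Denote its image by $\is/q\ir$, and let $f:F\to\Aa/\is$ be induced by $\Psi$. Put $m_0=1$, and $m_j=cp^{j-1}+1$ for $j\geq1$. Lemma \ref{digits} shows that $g-1\in p^j\Aa$ for $g\in Z_{m_j}$. By Proposition \ref{Psi}, $f$ is therefore invariant under $R_{m_\lambda}$. Moreover,
\begin{equation}\label{torsion}
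p^{\lambda-j+1}\Delta_rf=0\qquad(0\leq j\leq\lambda,\ r\in R_{m_j}).
\end{equation}
Indeed, $\Delta_r\Psi$ takes values in $(r-1)+p^j\ir$, which settles the case $j=0$. For $j\geq1$ put $s=\lambda-j+1$. For $k\geq2$ we have
$$\binom{p^s}k(r-1)^k\in p^{s-v_p(k)+j(k-1)}\ir\subset p^{s+j-1}\ir=q\ir.$$
Hence $p^s(r-1)\equiv r^{p^s}-1$ modulo $q\ir$. Both sides lie in $q\Aa$, and so in $\is$. This proves (\ref{torsion}).

We now apply Proposition \ref{straighten} successively for $j=\lambda,\lambda-1,\dots,1$, with
$$u=m_{j-1},\qquad m=cp^{j-1},\qquad M=\lambda-j+2.$$
Step $j$ alters the map by one annihilated by $p^{\lambda-j+2}$, so that (\ref{torsion}) persists for the indices $<j$. We end with an $R$-invariant map $f'$ which agrees with $f$ on $Z_{m_\lambda}$, and whose degree is at most
$$6cq+\sum_{j=1}^\lambda(\lambda-j+2)cp^j\leq6cq+cq\sum_{i\geq0}(i+2)2^{-i}=12cq.$$

Consider an element of $D_{12cq+1}(G)$. It belongs to $Z_{m_\lambda}(G)$, and so lifts to some $z\in Z_{m_\lambda}$. It also belongs to $D_{c+1}(G)$, so that $z-1\in\ir\cap q\Aa$. Since $f'$ induces a map of degree $\leq12cq$ on $G$, we have $f(z)=f'(z)=f'(1)=f(1)$. Proposition \ref{Psi} now gives $z-1\in\is$. Thus $z-r\in q\ir$ for some $r\in R$, and $zr^{-1}\in R$ by Proposition \ref{denominator}.\endproof

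\begin{cor}\label{omega}For every group $G$ one has $\bigcap_nD_n(G)=\bigcap_n\gamma_n(G)$. Every nilpotent group of class $\leq c$ embeds into the adjoint group of a ring in which all products of $24c^2+1$ elements vanish.\end{cor}

\proof The first assertion is immediate. For the second take the ring $\varpi/\varpi^{24c^2+1}$.\endproof

\section{Signed martingales and the quadratic lower bound}\label{S4}

We fix a prime $p$ and an integer $w\geq1$, and put $N=pw$. We shall construct a filtered group of length $\leq p+w-1$ in which $1+\varpi_N$ contains a non-trivial element. The construction involves a large integer $M$, and an integer $b$ which is divisible by $3$ and large compared with $M$.

\subsection{A linear form on words}--\vspace{1ex}

Let $\Sigma=\{u_1,\dots,u_{p-1},v_1,\dots,v_p\}$ be an alphabet. In the free ring on generators $X_a$, $a\in\Sigma$, put $X_*=\sum X_a$. Jacobson's formula \cite[Section V.7]{Ja} gives an identity
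\begin{equation}\label{jacobson}
X_*^p=\sum_aX_a^p+\Theta(X)+p\sum_aX_aW_a(X),
\end{equation}
where $\Theta$ is an integral combination of Lie monomials of length $p$, and the $W_a$ are integral non-commutative polynomials. Let $\Mm$ be the quotient of the free ring by the words of length $>p$ and the words with a repeated letter, cf. Milnor \cite{Mi}.

\begin{lma}\label{chi}There is a linear form $\chi:\Mm\to\ZZ$ such that $\chi(\Theta)$ is prime to $p$, and which vanishes on all brackets $[X_{a_1},[X_{a_2},\dots,[X_{a_k},X_*]]]$ with $k\geq0$.\end{lma}

\proof Let $S$ be a non-empty subset of $\{1,\dots,p\}$. To a word of length $p$ which has $v_i$ in position $i$ for each $i\in S$, and distinct letters $u_j$ in the other positions, assign the value $(-1)^{|S|-1}(|S|-1)!$. To all other words assign the value $0$.

Consider $\chi(W_1X_*W_2)$ for words $W_1,W_2$. It can be non-zero only if their total length is $p-1$, their letters are distinct, and each $v_i$ which occurs is in position $i$. Suppose that this is so, and that $s$ letters $v_i$ occur. Then exactly $s$ letters $u_j$ are unused. The value is $1$ if $s=0$, and $(-1)^ss!+s(-1)^{s-1}(s-1)!=0$ if $s>0$.

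Thus $\chi(W_1X_*W_2)$ equals $1$ if $W_1W_2$ is a permutation of $u_1\cdots u_{p-1}$, and $0$ otherwise. In particular $\chi(X_*)=0$. For $k\geq1$, all terms in the expansion of a bracket have the same value, and their signs add up to zero. Finally $\chi(X_*^p)=(p-1)!$ and $X_a^p=0$, so that $\chi(\Theta)$ is prime to $p$ by (\ref{jacobson}).\endproof

\subsection{A signed martingale}--\vspace{1ex}

Call \emph{index} a pair $\alpha=(a,j)\in\Sigma\times\{1,\dots,p\}$, and call $a$ its letter. Enumerate as $\pi_1,\dots,\pi_n$ the unordered pairs of indices with distinct letters. Put $\delta_s=2^sM$ and $P=p^{\delta_n}$.

\begin{lma}\label{martingale}There are a commutative ring $C$, finitely generated as an abelian group, a linear form $E:C\to\ZZ$ with $E(1)=1$, and elements $\nu_{\alpha,s}\in C$ for $\alpha\in\pi_s$, such that
\begin{itemize}
\item[(a)]$E(\nu_{\alpha,s}C)\subset p^{2\delta_s}\ZZ$;
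\item[(b)]the elements $y_\alpha=P+\sum_{s:\,\alpha\in\pi_s}Pp^{-\delta_s}\nu_{\alpha,s}$ satisfy $y_\alpha y_\beta=0$ whenever $\alpha$ and $\beta$ have distinct letters.
\end{itemize}\end{lma}

\proof Give the points of $\{1,2,3\}$ the masses $1,1,-1$, and let $E$ be integration over $\Omega=\{1,2,3\}^n$ for the product measure. Let $\mathcal F_s$ be the ring of functions $\Omega\to\ZZ$ which depend only on $\omega_1,\dots,\omega_s$. Let $\mathcal D_s\subset\mathcal F_s$ consist of those whose integral in the variable $\omega_s$ vanishes. Put
$$C_s=p^{\delta_s}\mathcal D_s+p^{2\delta_s}\mathcal F_s\quad\text{and}\quad C=\ZZ+C_1+\cdots+C_n.$$
We have $C_tC_s\subset C_s$ for $t\leq s$, and $E(C_s)\subset p^{2\delta_s}\ZZ$. Hence $C$ is a ring, and $E(C_sC)\subset p^{2\delta_s}\ZZ$.

Given $\omega\in\Omega$, we attach to each index a state, initially equal to $1$. At time $s$, with $\pi_s=\{\alpha,\beta\}$, we set to zero the state of $\alpha$, of $\beta$, or of both, according as $\omega_s=1$, $2$ or $3$. The increment $\epsilon_{\alpha,s}$ of the state of $\alpha$ at time $s$ belongs to $\mathcal D_s$, because the two outcomes which affect $\alpha$ have opposite masses. The same holds for $\beta$.

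Put $\nu_{\alpha,s}=p^{\delta_s}\epsilon_{\alpha,s}\in C_s$. Then (a) holds, and $y_\alpha$ is $P$ times the final state of $\alpha$. In each pair $\pi_s$ at least one final state is zero, which gives (b).\endproof

\subsection{The groups}--\vspace{1ex}

Put $\Bb=\Mm\otimes C$. Let $\ib$ be the ideal generated by the $X_a$, and let $\iy$ be the ideal generated by the $y_{(a,j)}X_a$. Then $\ib^{p+1}=0$. Also $\iy^2=0$, by Lemma \ref{martingale}b for distinct letters and by definition of $\Mm$ for equal letters. The ideals
$$\Bb_k=\ib^k+(\iy\cap\ib^{k-w+1}),$$
where $\ib^i=\Bb$ for $i\leq0$, therefore satisfy $\Bb_k\Bb_l\subset\Bb_{k+l}$ and $\Bb_{p+w}=0$.

Let $\Gamma$ be the group generated by the elements $x_a(f)=1+fX_a$ with $f\in C$. Note that $x_a(f+f')=x_a(f)x_a(f')$. We write $x_a=x_a(1)$. The subgroups $\Gamma_k=\Gamma\cap(1+\Bb_k)$ form a filtration of length $\leq p+w-1$, and $x_a(y_{(a,j)})\in\Gamma_w$.

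Put $Q=p^{2b/3}$ and $\chi_C=\chi\otimes E$. As $p^{b+1}$ divides $Q^2$, the set
$$R=\{g\in\Gamma\cap(1+Q\ib)\mid\chi_C(hgh^{-1}-1)\in p^{b+1}\ZZ\text{ for all }h\in\Gamma\}$$
is a normal subgroup. Let $G=\Gamma/R$, with the quotient filtration. This group is nilpotent of class $\leq p$ and is generated by finitely many elements of order dividing $p^{b+1}$. It is thus a finite $p$-group. For large $b$ the following relations hold in $G$:
\begin{equation}\label{relations}
x_a^{p^{b+1}}=1,\qquad x_a(\nu_{\alpha,s})^{p^{b+1-2\delta_s}}=1,\qquad\prod_ax_a^Q=1.
\end{equation}
The first is clear, and the second follows from Lemma \ref{martingale}a. For the third, the product, taken in any order, is congruent to $1+QX_*$ modulo $Q^2\Bb$. Conjugation by $x_a(f)$ is the operator $1+f\,\mathrm{ad}X_a$, because $X_a\Bb X_a=0$. Hence $\chi_C$ vanishes on all $\Gamma$-conjugates of $X_*$, by Lemma \ref{chi}.

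Let $F$ be the free group on the symbols $x_a$. Let $\zeta\in F$ be the product of powers of $p$-fold commutators obtained from $\Theta$ by reading brackets as group commutators. Its image in $\Gamma$ is $1+\Theta$. We denote by $z$ the image of $\zeta^{p^b}$ in $G$.

\begin{prp}\label{example}If $M$ is sufficiently large, and $b$ is sufficiently large compared with $M$, then $z\not=1$ and $z-1\in\varpi_N$.\end{prp}

\proof The integer $\chi_C(p^b\Theta)=p^b\chi(\Theta)$ is not divisible by $p^{b+1}$, so that $z\not=1$.

Since $\varpi/\varpi_N$ is a finite $p$-group, we may use coefficients in $\ZZ_{(p)}$. Put $\Aa=\ZZ_{(p)}F/\varpi^N$, with augmentation ideal $\ia$, and put $L_a=\log x_a\in\QQ\Aa$. Neither these nor $\zeta$ depend on $M$ or $b$. Let $\ik$ be the kernel of $\Aa\to\ZZ_{(p)}G/\varpi_N$. We have to show that $\zeta^{p^b}-1\in\ik$.

For $k=p^{b+1}$, the ideal $\ik$ contains
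$$x_a^k-1=k(x_a-1)\Big(1+\sum_{2\leq i<N}\frac1i\binom{k-1}{i-1}(x_a-1)^{i-1}\Big).$$
Inverting the last factor in $\QQ\Aa$, we get $p^{b+K}\ia\subset\ik$ for a constant $K$ independent of $M$ and $b$. Now expand $x_a^{p^{b+1}}$, $\prod x_a^Q$ and $\zeta^{p^b}$ by means of the exponential series. The terms of order $\geq2$ belong to $p^{-K'}Q^2\ia$ for another such constant $K'$, and hence to $\ik$ if $b$ is large. Thus (\ref{relations}) gives
\begin{equation}\label{linear}
p^{b+1}L_a\in\ik,\qquad Q\sum_aL_a\in\ik,\qquad\zeta^{p^b}-1-p^b\log\zeta\in\ik.
\end{equation}

We show next that
\begin{equation}\label{power}
p^{b-M}(N!\,L_a)^p\in\ik.
\end{equation}
The map $l_a:C\to\ZZ_{(p)}G/\varpi_N$ defined by
$$l_a(f)=\sum_{0<i<N}(-1)^{i-1}\frac{N!}i\,(x_a(f)-1)^i$$
is additive, by the functional equation of the logarithm. Each $l_a(y_{(a,j)})$ lies in the image of $\varpi_w$, so that $\prod_{j=1}^pl_a(y_{(a,j)})=0$. Multiply this identity by the integer $p^{b-M}P^{-p}$, and expand it using the definition of the $y_{(a,j)}$. The term without any $\nu$ is $p^{b-M}l_a(1)^p$.

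In any other term, the factors $l_a(\nu_{\alpha,s})$ have distinct times $s$, because $\pi_s$ contains at most one index with letter $a$. If $s$ is the largest of these times, the coefficient of the term has valuation at least
$$b-M-(\delta_1+\cdots+\delta_s)=b+M-2\delta_s\geq b+1-2\delta_s.$$
The term vanishes by the second relation in (\ref{relations}). This proves (\ref{power}).

Let $\mathfrak K$ be the ideal of $\QQ\Aa$ generated by the $L_a^p$, by $\sum L_a$ and by $\gamma_{p+1}(F)-1$. It does not depend on $M$ or $b$. By (\ref{linear}), (\ref{power}) and the equality $\gamma_{p+1}(G)=1$, any fixed element $\eta\in\mathfrak K$ satisfies $p^b\eta\in\ik$ once $M$, and then $b$, are large enough.

The logarithm of an $i$-fold commutator of generators is the corresponding Lie monomial in the $L_a$, plus longer Lie monomials. By descending induction on $i$, all Lie monomials of length $>p$ belong to $\mathfrak K$. Therefore $\log\zeta\equiv\Theta(L)$ modulo $\mathfrak K$. Moreover, $x_a-1$ is a multiple of $L_a$ in $\QQ[L_a]$, so that $(x_a-1)^p\in\mathfrak K$. Hence $L_a$ is congruent modulo $\mathfrak K$ to the element
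$$L_a'=\sum_{0<i<p}\frac{(-1)^{i-1}}i(x_a-1)^i\in\Aa.$$
Substituting the $L_a$ into (\ref{jacobson}) now yields
$$\log\zeta=-p\sum_aL_aW_a(L')+\eta$$
for a fixed element $\eta\in\mathfrak K$. After multiplication by $p^b$, every term on the right belongs to $\ik$. The last formula in (\ref{linear}) concludes the proof.\endproof

\begin{thm}\label{lower}For every prime $p\leq c$ one has $d(c)\geq p(c+1-p)$. In particular, $d(c)\geq\frac29c^2$ for all $c\geq1$, and $d(c)\geq(\frac14-o(1))c^2$.\end{thm}

\proof Apply Proposition \ref{example} with $w=c+1-p$, and then Proposition \ref{reduction}. For $c\geq2$, Bertrand's postulate provides a prime between $(c+1)/3$ and $2(c+1)/3$, while $d(1)=1$. The prime number theorem provides primes $p\sim c/2$.\endproof

\section{Folded objects and functors with abelian values}\label{S5}

Let $\EE$ be a pointed exact Mal'tsev category with binary sums. We use the following results of Berger and Bourn \cite[Theorem 6.8 and its proof, Propositions 6.1 and 6.13]{BB}.
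\begin{itemize}
\item The $n$-folded objects form a reflective subcategory $\Fld^n(\EE)$, with reflection $J^n$. They are $n$-nilpotent.
\item The kernel relation of $X\to J^n(X)$ is the direct image, under the folding map $X+\cdots+X\to X$ with $n+1$ summands, of the intersection of the kernel relations of the $n+1$ contraction maps. The $i$-th contraction map annihilates the $i$-th summand.
\item The functor $J^n$ has degree $\leq n$. In particular, the $n+1$ contraction maps on $J^n(X_1+\cdots+X_{n+1})$ are jointly monic.
\end{itemize}

We fix a regular projective object $P$, put $U=\mathrm{Hom}(P,-)$, and refer to the members of $U(X)$ as \emph{elements} of $X$. In a variety, with $P$ free on one generator, these are the usual elements.

\subsection{Group-valued functors}--\vspace{1ex}

Let $G$ be a functor from $\EE$ to groups which is \emph{based}, i.e. trivial on the null object. Its cross-effect $cr_k^G(X_1,\dots,X_k)$ is the intersection of the kernels of the $k$ contraction maps on $G(X_1+\cdots+X_k)$. The functor has \emph{degree $\leq n$} if $cr_{n+1}^G$ is trivial. By grouping summands one sees that all higher cross-effects are then trivial.

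Let $G_k(X)$ be the subgroup of $G(X)$ generated by the images under the folding maps of the $cr_l^G(X,\dots,X)$ with $l\geq k$.

\begin{lma}\label{functor}The subgroups $G_k(X)$ form a natural filtration of $G(X)$, which has length $\leq n$ if $G$ has degree $\leq n$. For each $d$, the associated functor $X\mapsto\varpi/\varpi_{d+1}$ has degree $\leq d$.\end{lma}

\proof An element of $cr_k^G$ and an element of $cr_l^G$, placed on disjoint sets of summands, have their commutator in $cr^G_{k+l}$. The case $l=1$ shows that $G_k(X)$ is normal, and the first assertion follows.

Let $X=X_1+\cdots+X_{d+1}$, and let $\pi_i$ be the idempotent endomorphism of $G(X)$ induced by annihilating $X_i$. The $\pi_i$ commute. Let $G_S$ consist of the elements annihilated by $\pi_i$ for $i\in S$, and fixed by $\pi_i$ for $i\not\in S$. Repeated use of $g=(g\,\pi_i(g)^{-1})\,\pi_i(g)$ shows that the subgroups $G_S$ generate $G(X)$.

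The group $G_\emptyset$ is trivial. For $S\not=\emptyset$, the group $G_S$ is the image of the cross-effect at $(X_i)_{i\in S}$. Mapping each $X_i$ into $X$, we see that $G_S\subset G_{|S|}(X)$.

The ideal $\varpi$ is spanned by the products $(g_1-1)\cdots(g_k-1)$ with $g_j\in G_{S_j}$. If some $i$ lies in none of the $S_j$, such a product is fixed by $\pi_i$. Otherwise it belongs to $\varpi_{d+1}$. Hence $\prod_i(1-\pi_i)$ annihilates $\varpi/\varpi_{d+1}$. This operator is the identity on the cross-effect, which must therefore vanish.\endproof

\begin{prp}\label{translations}The functor $UJ^n$ admits a natural injection into a based group-valued functor of degree $\leq n$.\end{prp}

\proof Write $J=J^n$. The object $J(X+P)$ is the sum of $J(X)$ and $J(P)$ in $\Fld^n(\EE)$. Let $\iota\in UJ(X+P)$ be its canonical element. The endomorphisms $\alpha$ of $J(X+P)$ under $J(X)$ correspond bijectively to the elements $\alpha(\iota)$ of $J(X+P)$.

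Let $G(X)$ be the group of automorphisms of $J(X+P)$ under $J(X)$ and over $J(P)$. Cobase-change makes $G$ a based functor. If $\alpha\in cr^G_{n+1}(X_1,\dots,X_{n+1})$, then $\alpha(\iota)$ and $\iota$ agree under the $n+1$ contraction maps associated with the summands $X_1,\dots,X_n,X_{n+1}+P$. They are thus equal, and $G$ has degree $\leq n$.

The map $P+P+P\to(P+P)\times_P(P+P)$, whose components fold the first two and the last two summands, is a regular epimorphism by \cite[Corollary 1.7]{BB}. Lift along it the element given by the second and the first inclusion. This yields a natural ternary operation $\mu$ on $U$ with $\mu(x,x,y)=y$ and $\mu(x,y,y)=x$.

Thus $U$ is a left exact functor into a Mal'tsev variety, and as such preserves nilpotent objects, cf. \cite[Section 4]{BB}. In a nilpotent algebra with Mal'tsev operation $\mu$, all maps $y\mapsto\mu(x,x',y)$ are bijective, by Freese-McKenzie \cite[Corollary 7.4]{FM}. This applies to $UJ(X+P)$.

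For $x\in UJ(X)$, let $\alpha_x$ be the endomorphism under $J(X)$ with $\alpha_x(\iota)=\mu(x,0,\iota)$. It lies over $J(P)$, since $\mu(0,0,\iota)=\iota$. Choose $y$ with $\mu(x,0,y)=\iota$, and define $\beta$ by $\beta(\iota)=y$. Then $\beta\alpha_x=1$. Moreover $\mu(x,0,\alpha_x(y))=\alpha_x(\iota)=\mu(x,0,\iota)$, so that $\alpha_x(y)=\iota$ and $\alpha_x\beta=1$. Hence $\alpha_x\in G(X)$.

The assignment $x\mapsto\alpha_x$ is natural. It is injective, because annihilating $P$ takes $\alpha_x(\iota)$ to $\mu(x,0,0)=x$.\endproof

\subsection{Comparison of the two calculi}

\begin{dfn}Two elements of an object $X$ are \emph{$d$-equivalent} if they are identified by every natural map $U\to\Phi$ of set-valued functors, where $\Phi$ is a based functor of degree $\leq d$ from $\EE$ to abelian groups.\end{dfn}

\begin{thm}\label{maltsev}Let $x,y$ be elements of an object $X$ of $\,\EE$.
\begin{itemize}
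\item[(a)]If $x$ and $y$ have the same image in $J^n(X)$, then they are $n$-equivalent;
\item[(b)]If $x$ and $y$ are $d(n)$-equivalent, in particular if they are $24n^2$-equivalent, then they have the same image in $J^n(X)$;
\item[(c)]In the category of groups, $d(n)$ cannot be replaced in (b) by a smaller integer.
\end{itemize}\end{thm}

\proof For (a), projectivity allows us to lift $x$ and $y$ along the folding map to elements $\tilde x,\tilde y$ which agree under all $n+1$ contraction maps. The difference of their images under a natural map $U\to\Phi$ lies in $cr_{n+1}^\Phi(X,\dots,X)$. It vanishes if $\Phi$ has degree $\leq n$.

For (b), let $G$ be given by Proposition \ref{translations}, filtered as in Lemma \ref{functor}. The functor $\Phi=\varpi/\varpi_{d(n)+1}$ has degree $\leq d(n)$. By Proposition \ref{reduction}, the natural map $G\to\Phi$ given by $g\mapsto g-1$ is injective. The composite $U\to UJ^n\to G\to\Phi$ therefore identifies only those elements which have the same image in $J^n(X)$.

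For (c), let $g_1,\dots,g_{d+1}$ belong to a group $X$, and place $g_i$ in the $i$-th summand of $X+\cdots+X$. In the group ring, $(g_1-1)\cdots(g_{d+1}-1)$ is then annihilated by every contraction map. Hence a natural map into a functor of degree $\leq d$ is polynomial of degree $\leq d$, and the elements of $D_{d+1}(X)$ are $d$-equivalent to $1$. Since $J^n(X)=X/\gamma_{n+1}(X)$ by \cite[Theorems 6.23 and 6.24]{BB}, the assertion follows.\endproof

\begin{cor}If $\,\EE$ has enough regular projectives, then an object $X$ is $n$-folded for some $n$ if and only if there is an integer $d$ such that, for every regular projective $P$, $d$-equivalent elements of $X$ are equal.\end{cor}

\proof Necessity follows from Theorem \ref{maltsev}b. Conversely, Theorem \ref{maltsev}a shows that the regular epimorphism $X\to J^d(X)$ is monic.\endproof

\subsection{On the dimension series of loops}--\vspace{1ex}

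For a loop $L$, let $\varpi^k\subset\ZZ L$ be spanned by the products of at least $k$ factors $g-1$, with any bracketing, and put $D_k(L)=L\cap(1+\varpi^k)$, cf. Mostovoy \cite{Mos}. Loops form a semi-abelian variety, so that the kernel of $L\to J^n(L)$ is the Higgins commutator $[L,\dots,L]$ of length $n+1$, cf. \cite[Remark 6.4]{BB}.

\begin{cor}\label{loops}For every loop $L$, the term $D_{24n^2+1}(L)$ of the dimension series is contained in the Higgins commutator of $L$ of length $n+1$.\end{cor}

\proof The argument for Theorem \ref{maltsev}c applies to products of $l>d$ factors with any bracketing, using the $l$-th cross-effect. It shows that the elements of $D_{d+1}(L)$ are $d$-equivalent to $1$. Theorem \ref{maltsev}b then gives the result.\endproof

\end{document}
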